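\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sm}{\setminus}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\tE}{\tilde E}
\newcommand{\bE}{\bar E}
\newcommand{\bX}{\bar X}
\newcommand{\hM}{\hat M}
\newcommand{\st}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}[1]{\noindent{\bf #1}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Virtual Triviality of Bundles with Negatively Curved Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed negatively curved manifold with cubulable fundamental group, for example an arithmetic hyperbolic manifold of simplest type. We prove that every fiber homotopically trivial bundle of closed manifolds homotopy equivalent to $M$, over a finite complex, becomes topologically trivial on a finite cover of the fiber. The dimensions of the fiber and the base are arbitrary. For these $M$, the Farrell--Ontaneda conjecture, the topological Smale conjecture and the four-dimensional Borel conjecture therefore hold virtually.
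\end{abstract}

\section*{Section 0. Introduction.}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\geq 2$ with negative sectional curvature, and $\Gamma=\pi_1(M)$. Let $TOP_0(M)$ and $DIFF_0(M)$ be the groups of homeomorphisms and diffeomorphisms of $M$ that are homotopic to the identity, with their usual topologies. The center of $\Gamma$ is trivial, so each of their elements has exactly one lift to the universal cover that commutes with $\Gamma$. This gives homomorphisms $TOP_0(M)\to TOP_0(\hM)$ and $DIFF_0(M)\to DIFF_0(\hM)$ for every finite cover $\hM$. Direct limits over $\hM$ are taken over the finite index subgroups of $\Gamma$.

Is $M$ topologically rigid in families? For hyperbolic surfaces and 3-manifolds $DIFF_0(M)$ is contractible \cite{EE}, \cite{Ga}. For $n\geq5$ a single manifold is still rigid: by Farrell and Jones \cite{FJ2}, a homotopy equivalence from a closed manifold to $M$ is homotopic to a homeomorphism. Families are not rigid. For hyperbolic $M$, the group $\pi_0TOP_0(M)$ is infinitely generated when $n\geq 11$ \cite{FJ1}, and so is $\pi_{n-4}TOP_0(M)$ when $n\geq4$ \cite{BG}. Farrell and Ontaneda \cite{FO} used diffeomorphisms of this kind to show that the space of negatively curved metrics on $M$ has infinitely many components for $n\geq10$, and that some $M$-bundles over spheres have no fiberwise negatively curved metric. They also proposed the following (see \cite{FG}, Section 1).

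\st{Conjecture.}{A smooth bundle over a simply connected finite complex, whose closed fibers carry a continuous family of negatively curved metrics, is topologically trivial.}

Farrell and Gogolev \cite{FG} proved that the associated bundle of unit tangent bundles is topologically trivial. They also note that pseudo-isotopy methods settle some cases in which the base is a sphere of dimension much smaller than $n$; see also \cite{BFJ}. Those methods rest on Igusa's stability theorem \cite{I}, which reaches degrees up to about $n/3$. In dimension four even the rigidity of a single hyperbolic manifold is, as far as we know, open. A recent preprint \cite{O} announces that the Borel conjecture fails for some aspherical 4-manifolds with word hyperbolic fundamental group.

We show that for a large class of $M$ every failure of topological rigidity disappears in a finite cover. Call $\Gamma$ {\it cubulable} if it acts properly and cocompactly on a CAT(0) cube complex. This holds for closed hyperbolic 3-manifolds and for closed arithmetic hyperbolic manifolds of simplest type \cite{BW}. The latter exist in every dimension, and include all closed arithmetic hyperbolic manifolds of even dimension. It also holds for the Gromov--Thurston branched covers treated in \cite{Gi} and for Ontaneda's Riemannian hyperbolizations \cite{LR}.

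Let $B$ be a finite connected simplicial complex. An {\it $M$-family over $B$} is a locally trivial bundle $p:E\to B$ of closed topological manifolds, together with a map $f:E\to M$ that is a homotopy equivalence on each fiber. The family is {\it trivial} if $f$ is homotopic to a map that is a homeomorphism on each fiber. Pulling back a finite cover $\hM\to M$ along $f$ gives an $\hM$-family $\hat E$ over the same base.

\st{Main Theorem.}{Let $M$ be a closed negatively curved manifold with cubulable fundamental group. For every $M$-family $E$ over a finite complex there is a finite cover $\hM\to M$ such that the family $\hat E$ is trivial.}

The bundle need not be smooth, and its fibers need not carry metrics. In the four corollaries below, $M$ is as in the Main Theorem. The first contains the virtual form of the Conjecture.

\st{Corollary 1.}{Let $n\geq3$ and let $E\to B$ be any bundle with fiber $M$ over a finite connected complex. There are finite covers $\hat B\to B$ and $\hM\to M$, and a finite covering map $\hat B\times\hM\to E$ lying over $\hat B\to B$. If $B$ is simply connected, then $\hat B=B$.}

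The second is a virtual form of the Smale conjecture in the topological category.

\st{Corollary 2.}{Every map from a finite complex to $TOP_0(M)$ becomes homotopic to the constant map at the identity in $TOP_0(\hM)$, for some finite cover $\hM$. Hence $\varinjlim\pi_kTOP_0(\hM)=0$ for all $k\geq0$.}

The third is the virtual Borel conjecture in dimension four.

\st{Corollary 3.}{Let $n=4$. Every homotopy equivalence from a closed topological manifold to $M$ lifts, over some finite cover of $M$, to a map homotopic to a homeomorphism. Every compact topological $h$-cobordism on $M$ has a finite cover which is a product.}

The fourth determines the virtual homotopy groups of the diffeomorphism group in all degrees. Let $Sect(M)$ be the space of sections of the bundle with fiber $TOP(n)/O(n)$ associated to the frame bundle of $M$. Its base point is the section given by the identity coset.

\st{Corollary 4.}{Let $n\geq5$. Then
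$$\varinjlim\pi_kDIFF_0(\hM)\cong\varinjlim\pi_{k+1}Sect(\hM)\qquad\mbox{for all }k\geq0 .$$
For $k=0$ this group is trivial.}

The components found in \cite{FO} are those of metrics $\phi_*g$ with $\phi\in DIFF_0(M)$. By Corollary 4, any finitely many of them merge in a finite cover.

\medskip
\pf{Remarks.} 1. The results of \cite{FJ1} and \cite{BG} show that the finite cover cannot be omitted from the Main Theorem. We do not address whether it can be omitted for negatively curved bundles, or in Corollary 3.

2. We prove nothing when $\Gamma$ is not cubulable, for instance when $M$ is quaternionic hyperbolic.
\medskip

The proof has two parts, and we need some terminology to state them. Let $X$ be the universal cover of $M$, let $S$ be its sphere at infinity, and put $\bX=X\cup S$. Fix an $M$-family $E$, and let $\tE\to E$ be the pullback of $X\to M$. In Section 2 we compactify $\tE$ to a disc bundle $\bE=\tE\cup(B\times S)$ on which $\Gamma$ acts. A {\it trivialization} is a homeomorphism $\bE\to B\times\bX$ over $B$ that is the identity on $B\times S$. A subgroup $G\subset\Gamma$ is {\it trivializing} if there is a $G$-equivariant trivialization. Subgroups of trivializing groups are trivializing, and the trivial group is trivializing (Lemma 2.1).

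A {\it wall} is a pair $w=\{\Omega,\Omega^*\}$ of disjoint non-empty open subsets of $S$, called its {\it sides}, such that the stabilizer $H_w\subset\Gamma$ of the pair is quasi-convex with limit set $\Lambda_w=S\sm(\Omega\cup\Omega^*)$. In Section 2 we attach to each wall a closed subset of $\bE$, its {\it slab}, and likewise a slab in $B\times\bX$. A non-empty subset $\cW$ of a $\Gamma$-orbit of walls is {\it sparse} if its slabs are pairwise disjoint in both spaces. A sparse set is the set of edges of a canonical tree $\cT(\cW)$ (Lemma 2.4). Color the vertices of this tree black and white, so that adjacent vertices have different colors.

\st{Theorem 1.}{Let $\cW$ be sparse, and let $G\subset\Gamma$ preserve $\cW$ and the coloring of $\cT(\cW)$. If the stabilizer in $G$ of every vertex is trivializing, then $G$ is trivializing.}

\st{Theorem 2.}{If $\Gamma$ is cubulable, there are a finite index subgroup $\Gamma'\subset\Gamma$ and sparse sets $\cW_1,\dots,\cW_m$ such that $\Gamma'$ preserves each $\cW_i$ and the coloring of $\cT_i=\cT(\cW_i)$, and no non-trivial element of $\Gamma'$ fixes a vertex in every $\cT_i$.}

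These imply the Main Theorem. We show, by induction on $i=0,\dots,m$, that a subgroup $G\subset\Gamma'$ which fixes a vertex in each of $\cT_{i+1},\dots,\cT_m$ is trivializing. For $i=0$ such a group is trivial. For $i>0$ the vertex stabilizers of $G$ in $\cT_i$ are trivializing by induction, and Theorem 1 applies. The case $i=m$ says that $\Gamma'$ is trivializing. Put $\hM=X/\Gamma'$. A $\Gamma'$-equivariant trivialization descends to a homeomorphism $\hat E\to B\times\hM$ over $B$. Its $X$-coordinate on $\tE$ is equivariantly homotopic, along geodesics, to the lift of $f$. So $\hat E$ is trivial.

Section 1 collects background and two lemmas. Section 2 constructs $\bE$, the slabs and the trees. Theorems 1 and 2 are proved in Sections 3 and 4, and the corollaries in Section 5.

\medskip
Here is the idea of Theorem 1 in the simplest case. Suppose that a totally geodesic hypersurface cuts $M$ in two. In the cover of $E$ that corresponds to the hypersurface, all fibers have the same boundary at infinity. Pushing this boundary inward along a collar gives two trivial subbundles with a slab $T$ between them. Suppose that $T$ embeds in $E$. Then $E=A\cup Z$ with $A\cap Z=T$, and each of $A$, $Z$, $T$ is a copy of the compactified cover of $E$ that corresponds to a smaller group. Assume that all three are trivial relative to their boundaries.

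The three trivializations need not agree on $T$, and they may move points very far. We combine them as follows. Replace $A$ by a product. This product contains a product copy of $T$; exchange it for the original $T$. Now $Z$ is whole again, and we replace it by a product. The induction always returns to the original bundle, so no errors accumulate.

Several ingredients come from earlier work. For tori, lifting to finite covers makes a homeomorphism small after rescaling, an idea familiar from the torus trick \cite{KS}; no such rescaling exists here. The use of compactified covers together with Alexander's trick is taken from \cite{FO}. The radial compression in Lemma 1.2 follows Ferry and Weinberger \cite{FW}. Induction over a hierarchy was used for families of 3-manifolds by Hatcher \cite{H}. The separation of walls in finite covers comes from Haglund and Wise \cite{HW} and Agol \cite{A}, and Markovic \cite{Ma} used it to extend group actions from the 2-sphere to the 3-ball.

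\section*{Section 1. Preliminaries.}

The space $\bX$ is a closed $n$-disc. Fix a metric on it, to which ``diam'' refers, and a point $o\in X$. Distances in $X$ are Riemannian. We use the following standard facts (see \cite{Bo}, \cite{BH}, \cite{KSh}).

\begin{enumerate}
\item Two sequences in $X$ at bounded distance from each other have the same limits in $S$.

\item Let $\gamma_i$ be distinct elements of $\Gamma$. If a compact set $K\subset\bX$ contains no accumulation point of $\gamma_i^{-1}o$, then ${\rm diam}\,\gamma_iK\to0$. Each $\gamma\neq1$ has two fixed points $\gamma^\pm\in S$, and $\gamma^k\to\gamma^+$ uniformly on compact subsets of $\bX\sm\{\gamma^-\}$ as $k\to\infty$.

\item A quasi-convex subgroup $H\subset\Gamma$ with limit set $\Lambda$ acts freely, properly discontinuously and cocompactly on $\bX\sm\Lambda$. The rays from $o$ to $\Lambda$ lie in a bounded neighborhood of $Ho$. If $H$ is infinite, it has finite index in the stabilizer of $\Lambda$.
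\end{enumerate}

The first lemma is the fiberwise form of Connelly's proof of the collaring theorem \cite{C}.

\st{Lemma 1.1.}{Let $Y\to B$ be a bundle of compact topological manifolds, and let $\partial Y$ be the union of the boundaries of the fibers. There is an embedding $c:\partial Y\times[0,2]\to Y$ over $B$ such that $c(y,0)=y$ and $c(\partial Y\times[0,2))$ is open.}

\pf{Proof.} Attach $\partial Y\times[-2,0]$ to $Y$ along $\partial Y\times\{0\}$. Cover $B$ by open sets $U_1,\dots,U_r$ over which $Y$ is trivial. Over $U_i$ choose a fiberwise collar $c_i(y,t)$, $0\leq t\leq1$, and put $c_i(y,t)=(y,t)$ for $t\leq0$. Choose continuous functions $\lambda_i\geq0$ on $B$, supported in $U_i$, with sum 2. Let $s_i=\lambda_1+\dots+\lambda_i$ and $Y_i=Y\cup\{(y,t):t\geq-s_i\}$, so that $Y_0=Y$.

Define a homeomorphism $Y_{i-1}\to Y_i$ by stretching each arc $c_i(y\times[-s_{i-1},1])$ affinely onto $c_i(y\times[-s_i,1])$ and fixing all other points. The composite $h:Y\to Y_r$ sends $y\in\partial Y$ to $(y,-2)$. Put $c(y,t)=h^{-1}(y,t-2)$. \eop

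The second lemma uses the $\alpha$-approximation theorem. Let $\beta$ be an open cover of a manifold $V$. A proper map $g:V'\to V$ is a {\it $\beta$-equivalence} if there are a map $k:V\to V'$ and homotopies $gk\simeq1$ and $kg\simeq1$ such that each track of the first, and the $g$-image of each track of the second, lies in a member of $\beta$.

\st{Theorem (\cite{CF} for $n\geq5$, \cite{FW} for $n=4$).}{Let $V$ be an $n$-manifold without boundary. For every open cover $\alpha$ of $V$ there is an open cover $\beta$ such that every $\beta$-equivalence from an $n$-manifold without boundary to $V$ is $\alpha$-close to a homeomorphism.}

\st{Lemma 1.2.}{Let $g:N\to M$ be a homotopy equivalence from a closed topological manifold, and let $\tilde g:\tilde N\to X$ be a lift. There is a homeomorphism $h:\tilde N\to X$ such that $h(y_i)\to\xi$ whenever $\tilde g(y_i)\to\xi\in S$.}

\pf{Proof.} If $g$ is homotopic to a homeomorphism, lift the homotopy and use Fact 1. This covers $n\leq3$, by surface theory, geometrization and Mostow rigidity.

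Let $n\geq4$. Let $\alpha$ be the cover of $X$ by open unit balls, and take $\beta$ from the theorem above. Lift a homotopy inverse of $g$ and the two homotopies equivariantly. By compactness their tracks, measured in $X$, have Riemannian diameter at most some $L$.

Identify $X$ with $\mathbb R^n$ by $\exp_o^{-1}$, which does not increase distances. Given $0=r_0<r_1<\cdots$ with increasing gaps, let $\lambda$ be the concave piecewise linear function with $\lambda(r_j)=j$. Define a homeomorphism $\rho$ of $X$ by $\rho(ru)=\lambda(r)u$ for unit vectors $u$. In the Euclidean metric $\rho$ is $(1/r_1)$-Lipschitz, and it is $(j/r_j)$-Lipschitz on $\{|x|\geq r_j\}$ for $j\geq1$.

Consider a set of diameter at most $L$ whose distance from $o$ lies in $[r_j,r_{j+1})$. Its image under $\rho$ meets the compact ball of radius $j+1$ and has Euclidean diameter at most $Lj/r_j$, or $L/r_1$ if $j=0$. If the $r_j$ grow fast enough, every such image lies in a member of $\beta$. Then $\rho\tilde g$ is a $\beta$-equivalence, so it is within distance 2 of a homeomorphism $h$. Since $\rho$ extends continuously by the identity on $S$, Fact 1 completes the proof. \eop

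\section*{Section 2. Space at infinity of a family.}

We keep the letters $p$ and $f$ for the projection $\tE\to B$ and the equivariant lift $\tE\to X$. The map $(p,f):\tE\to B\times X$ is proper. Put $\bE=\tE\sqcup(B\times S)$, and extend $(p,f)$ by the identity to a map $\bE\to B\times\bX$. Give $\bE$ the topology generated by the open subsets of $\tE$ and the preimages of the open subsets of $B\times\bX$. Then $\bE$ is compact and metrizable, and $\Gamma$ acts on it over $B$. For $\xi\in S$,
$$x_i\to(b,\xi)\quad\Longleftrightarrow\quad p(x_i)\to b\ \mbox{ and }\ f(x_i)\to\xi .$$

The {\it size} of a subset $Z\subset\bE$ is ${\rm diam}\,f(Z)$. A collection of subsets is {\it null} if, for each $\epsilon>0$, only finitely many members have size greater than $\epsilon$. A null collection whose members all meet $B\times S$ is locally finite at the points of $\tE$.

\st{Lemma 2.1.}{$\bE\to B$ is a bundle of $n$-discs with boundary $B\times S$, and it has $\Gamma$-equivariant local product structures. The trivial group is trivializing.}

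\pf{Proof.} Let $N$ be the fiber of $E$ over $b_0$, and let $\bar N=\tilde N\cup S$ be the fiber of $\bE$. Over a small compact contractible neighborhood $U$ of $b_0$ we have $\tE|_U\cong U\times\tilde N$ equivariantly. By equivariance and compactness, the distance from $f(b,y)$ to $f(b_0,y)$ is bounded. By Fact 1 the product structure extends, by the identity on $U\times S$, to an equivariant homeomorphism $\bE|_U\cong U\times\bar N$.

The map $h$ of Lemma 1.2 extends by the identity to a continuous bijection $\bar N\to\bX$, which is a homeomorphism by compactness. So $\bE$ is a bundle with fiber $\bX$ whose structure group is the group of homeomorphisms fixing $S$ pointwise. This group is contractible by Alexander's trick. Hence a trivialization exists. \eop

Let $w$ be a wall. The set $\Lambda_w$ is non-empty, because $S$ is connected. The equivariant map $f:\bE\sm(B\times\Lambda_w)\to\bX\sm\Lambda_w$ is proper. By Fact 3 and Lemma 2.1, the quotient of its domain by $H_w$ is a bundle of compact manifolds, with boundary $B\times(S\sm\Lambda_w)/H_w$. Lifting a collar from Lemma 1.1, we get an $H_w$-equivariant closed embedding over $B$
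$$c_w:B\times(S\sm\Lambda_w)\times[0,2]\longrightarrow\bE\sm(B\times\Lambda_w),\qquad c_w(b,\xi,0)=(b,\xi).$$
We make this choice for one wall in each $\Gamma$-orbit, and translate it to the others. For a side $\Omega$ of $w$, with opposite side $\Omega^*$, define
$$\begin{array}{ll}
\mbox{the {\it cap}}&P(\Omega)=c_w(B\times\Omega\times[0,1)),\\
\mbox{the {\it face}}&F(\Omega)=c_w(B\times\Omega\times\{1\}),\\
\mbox{the {\it slab}}&T_w=\bE\sm(P(\Omega)\cup P(\Omega^*)),\\
\mbox{the {\it half}}&Q(\Omega)=P(\Omega)\cup T_w=\bE\sm P(\Omega^*).
\end{array}$$
Caps are open, and slabs and halves are closed. The slab meets $B\times S$ in $B\times\Lambda_w$. Since $c_w$ is a closed embedding,
\begin{equation}\label{face}
\overline{P(\Omega)}\cap T_w\cap\tE=F(\Omega).
\end{equation}
Define $\pi_\Omega:\bE\to\bE$ by $c_w(b,\xi,t)\mapsto c_w(b,\xi,1+t/2)$ for $\xi\in\Omega$, and by the identity elsewhere. It fixes $P(\Omega^*)$ pointwise and maps $Q(\Omega)$ bijectively onto $T_w$.

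\st{Lemma 2.2.}{$\pi_\Omega$ is a homeomorphism from $\bE$ onto $Q(\Omega^*)$, and $\pi_w=\pi_\Omega\pi_{\Omega^*}$ is a homeomorphism from $\bE$ onto $T_w$. In particular, halves and slabs are connected.}

\pf{Proof.} Both maps are bijections onto the stated sets, and $\pi_\Omega$ is continuous off $B\times\Lambda_w$. Suppose that $x_i=c_w(b_i,\xi_i,t_i)$ converges to $x\in B\times\Lambda_w$. By cocompactness there are a compact set $K\subset\bX\sm\Lambda_w$ and elements $h_i\in H_w$ such that $f$ maps the arc $c_w(b_i,\xi_i,[0,2])$ into $h_iK$. No element occurs infinitely often among the $h_i$, because $f(x_i)$ converges to a point of $\Lambda_w$. By Fact 2 the sizes of these arcs tend to zero. So $\pi_\Omega(x_i)\to x$. Thus $\pi_\Omega$ is continuous, and the lemma follows from the compactness of $\bE$. \eop

\st{Lemma 2.3.}{Let $\epsilon>0$. All but finitely many walls in a $\Gamma$-orbit have a half of size less than $\epsilon$.}

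\pf{Proof.} Suppose that the distinct walls $\gamma_iw$ have no such half. Multiplying $\gamma_i$ on the right by an element of $H_w$, we may assume that all $\gamma_i^{-1}o$ lie in one compact subset of $\bX\sm\Lambda_w$. After passing to a subsequence they converge to a point in a side of $w$, say $\Omega^*$. The compact set $f(Q(\Omega))$ misses $\Omega^*$. By Fact 2 the size of $\gamma_iQ(\Omega)$ tends to zero, a contradiction. \eop

Everything above applies also to the product family $E^0=B\times M$. We mark its objects with a superscript 0; thus $\bE^0=B\times\bX$. Recall that $\cW$ is sparse when the slabs $T_w$, $w\in\cW$, are pairwise disjoint, and so are the slabs $T^0_w$.

\st{Lemma 2.4.}{Let $\cW$ be sparse.

{\rm (a)} If $\Omega$ and $\Omega'$ are disjoint sides of different walls of $\cW$, then $Q(\Omega)\cap Q(\Omega')=\emptyset$.

{\rm (b)} There is a canonical tree $\cT(\cW)$ with edge set $\cW$, in which the two half-trees determined by an edge correspond to its two sides, and inclusion of half-trees corresponds to inclusion of sides.}

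\pf{Proof.} Let $w\neq w'$ belong to $\cW$. Slabs are connected, so each of $T_w$, $T_{w'}$ lies in a cap of the other wall. Name the sides so that $T_{w'}\subset P(\Omega^*)$ and $T_w\subset P(\Omega'^*)$. The connected set $Q(\Omega)$ contains $T_w$ and misses $T_{w'}$. It therefore lies in $P(\Omega'^*)$, that is, $Q(\Omega)\cap Q(\Omega')=\emptyset$.

On $S$ this says that the closed sets $\Omega\cup\Lambda_w$ and $\Omega'\cup\Lambda_{w'}$ are disjoint. So $\Omega\subsetneq\Omega'^*$ and $\Omega'\subsetneq\Omega^*$. Also $\Omega^*\cap\Omega'^*\neq\emptyset$, since $S$ is connected. Hence $\Omega,\Omega'$ is the only disjoint pair formed by a side of $w$ and a side of $w'$. This gives (a).

It also shows that the sides, ordered by inclusion, form a nested set on which $*$ reverses the order. If $\Omega_1\subset\Omega\subset\Omega_2$, then both $Q(\Omega)$ and $Q(\Omega^*)$ have size at least $\min({\rm diam}\,\Omega_1,{\rm diam}\,\Omega_2^*)$. By Lemma 2.3, only finitely many sides lie between two given ones. By Dunwoody's theorem \cite{D}, a nested set with this finiteness property is the set of half-trees of a canonical tree. \eop

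Fix a sparse set $\cW$. For a vertex $v$, let $\cO(v)$ be the set of sides of the edges at $v$ whose half-trees do not contain $v$. By Lemma 2.4 the halves $Q(\Omega)$, $\Omega\in\cO(v)$, are pairwise disjoint. Put
$$A_v=\bE\sm\bigcup_{\Omega\in\cO(v)}P(\Omega),\qquad R_v=\bE\sm\bigcup_{\Omega\in\cO(v)}Q(\Omega).$$
The set $A_v$ is compact, and
\begin{equation}\label{piece}
A_v=R_v\sqcup\bigsqcup_{w\ni v}T_w .
\end{equation}

\st{Lemma 2.5.}{{\rm (a)} The collections $\{T_w\}$ and $\{A_v\}$ are null. For each $v$, so is $\{Q(\Omega):\Omega\in\cO(v)\}$.

{\rm (b)} Every point of $\tE$ lies in exactly one of the sets $R_v$, $T_w$.}

\pf{Proof.} (a) For slabs this is immediate from Lemma 2.3. Fix an edge $w_0$. Its slab has positive size, so Lemma 2.3 also shows that
\begin{equation}\label{null}
\{Q(\Omega):T_{w_0}\subset Q(\Omega^*)\}\ \mbox{ is null.}
\end{equation}
Taking $w_0$ incident to $v$ gives the last assertion.

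Now let $v_0$ be an end of $w_0$. For $v\neq v_0$, let $\Omega_v\in\cO(v)$ be the side whose half-tree contains $v_0$. These sides are distinct. We have $A_v\subset Q(\Omega_v^*)$, and $T_{w_0}\subset Q(\Omega_v)$ by Lemma 2.4. So $\{A_v\}$ is null by (\ref{null}).

(b) Every half-tree not containing $v$ is contained in the half-tree of a member of $\cO(v)$. By Lemma 2.4(a), $R_v$ is therefore the intersection of the caps of {\it all} sides whose half-trees contain $v$. Hence the sets in question are pairwise disjoint.

Let $x\in\tE$ lie in no slab, and start at any vertex $v_0$. If $x\notin R_{v_0}$, then $x\in P(\Omega_1)$ for some $\Omega_1\in\cO(v_0)$. Cross the corresponding edge and repeat. The resulting path does not backtrack, because $x\notin P(\Omega_i^*)$. If it were infinite, $x$ would lie in infinitely many members of a collection of the form (\ref{null}), contradicting local finiteness. So the path stops at a vertex $v$ with $x\in R_v$. \eop

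\section*{Section 3. Proof of Theorem 1.}

Let $\cW$ and $G$ be as in Theorem 1. The tree depends only on the walls, so it is the same for $E$ and $E^0$. All maps in this section commute with the projections to $B$.

For a vertex $v$, let $\pi_v:\bE\to A_v$ be the identity on $R_v$ and equal to $\pi_\Omega$ on $Q(\Omega)$, for each $\Omega\in\cO(v)$.

\st{Claim 1.}{$\pi_v$ is a homeomorphism.}

\pf{Proof of Claim 1.} It is a bijection by (\ref{piece}), so we need only check continuity. Let $x_i\to x$. If all $x_i$ lie in one $Q(\Omega)$, $\Omega\in\cO(v)$, then Lemma 2.2 applies. After passing to a subsequence, we may therefore assume that each such half contains at most one term.

Then each $\pi_\Omega$ fixes almost all $x_i$, so it fixes $x$. Hence $\pi_v(x)=x$. For each $i$, either $\pi_v(x_i)=x_i$, or these two points lie in a common half. By Lemma 2.5(a) the sizes of these halves tend to zero, and the second case can occur infinitely often only if $x\in B\times S$. So $\pi_v(x_i)\to x$. \eop

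Call a map {\it standard on} $F(\Omega)$ if it sends $c_w(b,\xi,1)$ to $c^0_w(b,\xi,1)$ for all $b\in B$ and $\xi\in\Omega$.

\st{Claim 2.}{There are homeomorphisms $\tau_v:A_v\to A^0_v$ and $\tau_w:T_w\to T^0_w$, for all vertices $v$ and edges $w$, with the following properties.

{\rm (a)} $\tau_{\gamma v}=\gamma\tau_v\gamma^{-1}$ and $\tau_{\gamma w}=\gamma\tau_w\gamma^{-1}$ for $\gamma\in G$.

{\rm (b)} They fix the points of $B\times S$ in their domains, and send points of $\tE$ to points of $\tE^0$.

{\rm (c)} $\tau_v$ is standard on $F(\Omega)$ for all $\Omega\in\cO(v)$, and $\tau_w$ is standard on both faces of $T_w$.}

\pf{Proof of Claim 2.} The vertex stabilizers $G_v$ are trivializing. Since $G$ preserves the coloring, an edge stabilizer $G_w$ lies in a vertex stabilizer, so it is also trivializing. For one vertex $v$ and one edge $w$ in each $G$-orbit, choose trivializations $\theta_v$ and $\theta_w$ that are equivariant for $G_v$ and $G_w$ respectively. Put
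$$\tau_v=\pi^0_v\,\theta_v\,\pi_v^{-1},\qquad \tau_w=\pi^0_w\,\theta_w\,\pi_w^{-1}.$$
These maps are equivariant for the stabilizers, so we can use (a) to define the remaining ones.

The sets $A_v$ and $A_v^0$ have the same intersection with $B\times S$, and $\pi_v$, $\pi_v^0$, $\theta_v$ fix it pointwise. This gives (b). If $\xi\in\Omega\in\cO(v)$, and $\Omega$ is a side of $w$, then $\pi_v(b,\xi)=c_w(b,\xi,1)$ and $\pi_v^0(b,\xi)=c^0_w(b,\xi,1)$. Since $\theta_v$ fixes $(b,\xi)$, this gives (c). The same arguments apply to $\tau_w$. \eop

\st{Claim 3.}{Let each $\sigma_i$ be one of the maps $\tau_v$, $\tau_w^{-1}$, and let $x_i$ lie in its domain. If $x_i\to(b,\xi)\in B\times S$, then $\sigma_i(x_i)\to(b,\xi)$.}

\pf{Proof of Claim 3.} We may assume that the $\sigma_i$ are all equal or all distinct. In the first case use continuity and Claim 2(b). In the second, the sizes of the domain and the image of $\sigma_i$ tend to zero, by Lemma 2.5(a) for $E$ and $E^0$. The domain and the image share a point of $B\times S$, so the claim follows. \eop

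From now on $a$ denotes a black vertex and $z$ a white one. By Lemma 2.5(b) and (\ref{piece}), every point of $\tE$ lies in exactly one of the sets $A_a$, $R_z$. Define $\tau:\bE\to\bE^0$ to be the identity on $B\times S$, and for $x\in\tE$ put
$$\tau(x)=\left\{\begin{array}{lll}
\tau_a(x)&\mbox{if }x\in A_a\mbox{ and }\tau_a(x)\in R_a^0,&\mbox{(i)}\\
\tau_z\tau_w^{-1}\tau_a(x)&\mbox{if }x\in A_a\mbox{ and }\tau_a(x)\in T_w^0,\ w=[a,z],&\mbox{(ii)}\\
\tau_z(x)&\mbox{if }x\in R_z.&\mbox{(iii)}
\end{array}\right.$$
By Claim 2(a), $\tau$ is $G$-equivariant.

\st{Claim 4.}{$\tau$ is a bijection.}

\pf{Proof of Claim 4.} Delete the points of $B\times S$ from all the sets below. By Claim 2(b), the restriction of $\tau$ to $\tE$ is the composite of the following bijections, given in turn by the $\tau_a$, the $\tau_w^{-1}$ and the $\tau_z$:
$$\begin{array}{rcl}
\tE=\bigsqcup A_a\sqcup\bigsqcup R_z&\longrightarrow&\bigsqcup A^0_a\sqcup\bigsqcup R_z\ =\ \bigsqcup R^0_a\sqcup\bigsqcup T^0_w\sqcup\bigsqcup R_z\\[3pt]
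&\longrightarrow&\bigsqcup R^0_a\sqcup\bigsqcup T_w\sqcup\bigsqcup R_z\ =\ \bigsqcup R^0_a\sqcup\bigsqcup A_z\\[3pt]
&\longrightarrow&\bigsqcup R^0_a\sqcup\bigsqcup A^0_z\ =\ \tE^0 .
\end{array}$$
\eop

\st{Claim 5.}{$\tau$ is continuous.}

\pf{Proof of Claim 5.} Let $x_i\to x$. We may assume that all $x_i$ lie in $\tE$ and fall under the same one of the cases (i), (ii), (iii). If $x\in B\times S$, then $\tau(x_i)\to x$ by one or three applications of Claim 3.

Let $x\in\tE$. By local finiteness we may assume that the vertices, and in case (ii) the edge, in the formula for $\tau(x_i)$ do not depend on $i$. For an edge $w=[a,z]$, write $\Omega_a$ and $\Omega_z$ for the sides whose half-trees contain $a$ and $z$. Then $\Omega_z\in\cO(a)$ and $\Omega_a\in\cO(z)$. So Claim 2(c) gives
\begin{equation}\label{agree}
\tau_a=\tau_w\ \mbox{ on }F(\Omega_z),\qquad \tau_z=\tau_w\ \mbox{ on }F(\Omega_a).
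\end{equation}

In case (i), $\tau(x_i)\to y=\tau_a(x)$. If $y\in R_a^0$, then $\tau(x)=y$. Otherwise $y\in T_w^0$ for some edge $w=[a,z]$. Since $y$ is a limit of points of $R^0_a\subset P^0(\Omega_a)$, it lies in $F^0(\Omega_a)$ by (\ref{face}). By (\ref{agree}), $\tau(x)=\tau_z\tau_w^{-1}(y)=y$.

In case (ii) the defining condition is closed, so $\tau(x_i)\to\tau(x)$.

In case (iii), $\tau(x_i)\to\tau_z(x)$. If $x\in R_z$, this limit is $\tau(x)$. Otherwise $x\in T_w$ for some edge $w=[a,z]$, and $x\in F(\Omega_z)$ by (\ref{face}). By (\ref{agree}), $\tau_a(x)=\tau_w(x)\in T_w^0$. So $\tau(x)=\tau_z\tau_w^{-1}\tau_a(x)=\tau_z(x)$. \eop

Since $\bE$ is compact, $\tau$ is a homeomorphism. It is a $G$-equivariant trivialization, and Theorem 1 follows.

\section*{Section 4. Proof of Theorem 2.}

Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex $C$. A subgroup is {\it separable} if it is an intersection of finite index subgroups. We use the following result.

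\st{Theorem (Agol \cite{A}, Haglund--Wise \cite{HW}).}{A cubulable word hyperbolic group is virtually compact special, and its quasi-convex subgroups are separable.}

\st{Lemma 4.1.}{There is a set $\mathcal H$ of walls, consisting of finitely many $\Gamma$-orbits, such that any two distinct points of $S$ lie on opposite sides of some wall of $\mathcal H$.}

\pf{Proof.} The space $C$ is Gromov hyperbolic, and its boundary is equivariantly identified with $S$. We use the basic properties of hyperplanes \cite{Sa}. There are finitely many orbits of them. Each hyperplane $J$ is convex, and its stabilizer acts cocompactly on it. So this stabilizer is quasi-convex, with limit set $\partial J$.

The limit sets of the two half-spaces of $J$ cover $S$ and intersect in $\partial J$. Their complements are disjoint open sets with union $S\sm\partial J$. When both are non-empty they form a wall, by the last statement of Fact 3. Let $\mathcal H$ consist of these walls.

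Given $\xi\neq\eta$ in $S$, take a geodesic line $\ell$ in $C$ joining them. Since $C$ is finite dimensional, two sufficiently distant points of $\ell$ lie strictly on opposite sides of some hyperplane $J$. The function $d(\ell(t),J)$ is convex, is positive at these two points, and vanishes between them. It therefore stays positive beyond them and tends to infinity in both directions. So $\xi$ and $\eta$ lie on opposite sides of the wall given by $J$. \eop

\st{Lemma 4.2.}{There is a finite index normal subgroup $\Gamma_1\subset\Gamma$ all of whose orbits in $\mathcal H$ are sparse.}

\pf{Proof.} Let $w\in\mathcal H$ and $H=H_w$. Let $D$ be the set of $\gamma\in\Gamma$ such that $\gamma T_w$ meets $T_w$ or $\gamma T^0_w$ meets $T^0_w$. We first show that $d(Ho,\gamma Ho)$ is bounded for $\gamma\in D$.

The set $T_w\cap\tE$ is closed in $\bE\sm(B\times\Lambda_w)$, so $H$ acts cocompactly on it. Its image under $f$ thus lies in a bounded neighborhood of $Ho$. The same holds for $T_w^0$. This gives the bound when the slabs meet away from $B\times S$. Otherwise there is a point $\xi\in\Lambda_w\cap\gamma\Lambda_w$. By Fact 3 the rays from $o$ and $\gamma o$ to $\xi$ stay uniformly close to $Ho$ and $\gamma Ho$. The distance between these two rays is zero, so we again get the bound.

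Hence $D$ is a finite union of double cosets of $H$. By separability there is a finite index subgroup $K_w\supset H$ with $K_w\cap D=H$. Do this for one wall $w$ in each $\Gamma$-orbit of $\mathcal H$, and let $\Gamma_1$ be a finite index normal subgroup contained in all these $K_w$.

Let $w$ be one of the chosen walls, $\delta\in\Gamma$ and $\gamma\in\Gamma_1$. If the slabs of $\delta w$ and $\gamma\delta w$ meet, in $\bE$ or in $\bE^0$, then $\delta^{-1}\gamma\delta\in K_w\cap D=H$. So $\gamma\delta w=\delta w$. \eop

Let $\cW_1,\dots,\cW_m$ be the $\Gamma_1$-orbits in $\mathcal H$. Let $\Gamma'\subset\Gamma_1$ be the subgroup that preserves the colorings of all the trees $\cT_i$. It has index at most $2^m$.

Let $1\neq\gamma\in\Gamma'$. By Lemma 4.1 there is a wall $\{\Omega,\Omega^*\}$ in some $\cW_i$ with $\gamma^+\in\Omega$ and $\gamma^-\in\Omega^*$. By Fact 2, $\gamma^k(S\sm\Omega^*)\subset\Omega$ for large $k$. Thus $\gamma^k$ maps a half-tree of $\cT_i$ properly into itself. An automorphism fixing a vertex $v$ cannot do this. Indeed, the two half-trees would both contain $v$ or both miss it, and their defining edges would be equidistant from $v$. So $\gamma$ fixes no vertex of $\cT_i$, and Theorem 2 follows.

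\section*{Section 5. Proofs of the Corollaries.}

\pf{Proof of Corollary 1.} Since $M$ is aspherical and $\Gamma$ has trivial center, the space of self homotopy equivalences of $M$ is weakly equivalent to the discrete group $Out(\Gamma)$. This group is finite for $n\geq3$ (\cite{Gr}, 5.4.A). Let $\hat B$ correspond to the kernel of the monodromy $\pi_1(B)\to Out(\Gamma)$. The pullback of $E$ to $\hat B$ is fiber homotopically trivial, and the Main Theorem applies to it. \eop

\pf{Proof of Corollary 2.} Let $u:K\to TOP_0(M)$ be the map. Add a disjoint point to $K$ and send it to the identity. Let $B=C_-\cup C_+$ be the union of two cones on $K$. Form $E$ by gluing $(k,x)\in C_-\times M$ to $(k,u(k)x)\in C_+\times M$.

Let $f$ be the projection on $C_+\times M$. Extend it over $C_-\times M$ using the geodesic homotopies from the $\Gamma$-equivariant lifts of the $u(k)$ to the identity. This makes $E$ an $M$-family, and $\hat E$ is the bundle glued by the lift $\hat u:K\to TOP_0(\hM)$.

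Choose $\hM$ so that $\hat E$ is trivial. We get maps $\theta_\pm:C_\pm\to TOP_0(\hM)$ with $\hat u=\theta_+^{-1}\theta_-$ on $K$. Hence $\hat u$ is homotopic to a constant. The added point shows that this constant lies in the path component of the identity. \eop

\pf{Proof of Corollary 3.} The first statement is the Main Theorem with $B$ a point. Let $V$ be an $h$-cobordism on $M$. By the first statement, some finite cover of $V$ has a homotopy equivalence to $\hM\times[0,1]$ that is a homeomorphism on the boundary. Farrell and Jones \cite{FJ2} proved that $\hM\times D^k$ is topologically rigid relative to its boundary when $n+k\geq5$. Apply this with $k=1$. \eop

\pf{Proof of Corollary 4.} Let $TOP_0/DIFF_0$ denote the homotopy fiber of the map $BDIFF_0(\hM)\to BTOP_0(\hM)$. For $n\geq5$, smoothing theory (\cite{BL}; \cite{KS}, Essay V) gives isomorphisms $\pi_j(TOP_0/DIFF_0)\cong\pi_jSect(\hM)$ for $j\geq1$. They are defined by derivatives, so they commute with lifting to covers. Thus there are natural exact sequences
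$$\pi_{k+1}TOP_0(\hM)\to\pi_{k+1}Sect(\hM)\to\pi_kDIFF_0(\hM)\to\pi_kTOP_0(\hM).$$
By Corollary 2 the outer terms vanish in the direct limit. This gives the isomorphism.

For the last statement we may assume that $\hM$ is orientable. The obstructions to contracting a loop in $Sect(\hM)$ lie in the groups $H^j(\hM;\pi_{j+1}(TOP(n)/O(n)))$, $0\leq j\leq n$. In this range the coefficient group is $\pi_{j+1}(TOP/O)$, which is finite, and is zero for $j=0$ (\cite{KS}, Essay V).

Virtually compact special groups are good in the sense of Serre \cite{Sc}. That is, for $\Gamma$ and its finite index subgroups, every cohomology class of positive degree with finite coefficients vanishes on a further subgroup of finite index. So we can kill the obstructions one after another by passing to finite covers. \eop

\end{document}
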